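\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim}{Claim}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\tW}{\widetilde W}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\operatorname{wt}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Thimbles and the toric Mori program]{Homogeneous coordinate rings, Lefschetz thimbles\\ and the toric Mori program}
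\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for projective toric stacks, with no condition on the canonical class, taking as mirror the part of the Landau--Ginzburg model which lies over a disc. Every line bundle corresponds to a Lefschetz thimble. As the disc shrinks, the resulting decomposition of the Fukaya--Seidel category agrees with the decomposition of the derived category induced by the toric Mori program. This was conjectured by Ballard, Diemer, Favero, Katzarkov and Kerr.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Kontsevich's mirror conjecture \cite{Ko} for toric varieties which need not be Fano. Abouzaid \cite{Ab06} recovered the homogeneous coordinate ring of a smooth projective toric variety from Lagrangians with boundary on a level set of the mirror Laurent polynomial. When the anticanonical class is not nef, this polynomial has too many critical points, and his Lagrangians cannot generate its Fukaya--Seidel category. We determine the part which they do generate, and then account for the rest.

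Let $a_1,\dots,a_m$ be non-zero vectors of $\bZ^n$ whose convex hull contains the origin in its interior, and let $\nu\in\bR^m$ be generic in the sense of Section \ref{background}. Consider
\[
W=\sum_k t^{-\nu_k}z^{a_k}\colon(\bC^\star)^n\to\bC,\qquad
Q_\lambda=\{u\in\bR^n : \langle a_k,u\rangle\le\nu_k+\lambda \text{ for all }k\}.
\]
The polytope $Q_\lambda$ changes type at finitely many \emph{walls} $\lambda_1<\dots<\lambda_N$. It is empty for $\lambda<\lambda_1$. For $\lambda_j<\lambda<\lambda_{j+1}$, where $\lambda_{N+1}=\infty$, it is simple, and its normal fan together with the $a_k$ defines a smooth projective toric Deligne--Mumford stack $X_j$. We put $X_0=\emptyset$.

Every such stack with trivial generic stabilizer arises in this way: let the $a_k$ be its ray generators, $\nu$ a generic ample class, and $\lambda=0$. Lowering $\lambda$ adds a multiple of the canonical class to $\nu$, so $X_N\dashrightarrow\dots\dashrightarrow X_1$ is a run of the Mori program with scaling.

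Choose $\lambda'_j\in(\lambda_j,\lambda_{j+1})$, and let $D_j\subset\bC$ be the disc of radius $r_j=t^{\lambda'_j}$ about the origin. Let $\cF_j$ be the Fukaya--Seidel category of $W$ over $D_j$, that is, the derived category of the directed $A_\infty$ category of its vanishing cycles. We put $\cF_0=0$. To each line bundle $\cO(d)$ on $X_j$ we will attach a Lagrangian section $L(d)$.

\begin{thm}\label{main1}
For large $t$ and every $j$, there is an equivalence $D^b(X_j)\cong\cF_j$ which takes $\cO(d)$ to $L(d)$. Each $L(d)$ is isomorphic to a Lefschetz thimble.
\end{thm}

In particular $\bigoplus_{k\ge0}\Hom^0(L(0),L(kd))$ is the homogeneous coordinate ring when $\cO(d)$ is ample, which is the statement of \cite{Ab06} in our setting.

Both categories decompose at the wall $\lambda_j$. The wall has a centre $Z$, which is a smaller toric stack, and a discrepancy $\mu\ge1$. For each integer $w$ there is a window embedding $\jmath_w$ and a semiorthogonal decomposition
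\begin{equation}\label{sodB}
D^b(X_j)=\langle\cZ_{w-\mu},\dots,\cZ_{w-1},\jmath_wD^b(X_{j-1})\rangle,\qquad \cZ_v\cong D^b(Z).
\end{equation}
On the other side, the critical values in $D_j-D_{j-1}$ form $\mu$ clusters around a circle. Extending vanishing paths through a gap between the clusters gives an embedding $\iota_w$ and a decomposition
\begin{equation}\label{sodA}
\cF_j=\langle\cC_{w-\mu},\dots,\cC_{w-1},\iota_w\cF_{j-1}\rangle,
\end{equation}
in which each $\cC_v$ is generated by the thimbles of one cluster.

\begin{thm}\label{main2}
Let $t$ be large, and choose an integer $w$ at each wall. There are equivalences $\Phi_j\colon D^b(X_j)\to\cF_j$, taking each $\cO(d)$ to a shift of $L(d)$, such that at the wall $\lambda_j$
\[
\Phi_j\circ\jmath_w\cong\iota_w\circ\Phi_{j-1}\qquad\text{and}\qquad\Phi_j(\cZ_v)=\cC_v\quad\text{for all }v\in\bZ.
\]
\end{thm}

Iterating, $\Phi_j$ matches the decomposition of $D^b(X_j)$ given by the whole run with the decomposition of $\cF_j$ by annuli and clusters. This is \cite[Conjecture 1]{BDFKK}.

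The paper is arranged as follows. Section 2 states the foundational results in Floer theory that we use; these are quoted and not reproved. Section 3 recalls the toric wall-crossing and locates the critical values. In Section 4 we choose a K\"ahler form adapted to $W$ and localize $W$ near the boundaries of the discs. In Section 5 we construct the $L(d)$ and prove both theorems. The main new ingredient is an inequality (Proposition \ref{orth}) which separates a section from the thimbles of a cluster in exactly the range predicted by \eqref{sodB}.

Here is how the results relate to earlier work. Abouzaid \cite{Ab09} extended his theorem to a full embedding of the derived category. If the Laurent polynomial is replaced by a stop or an admissibility condition built from the fan, mirror symmetry is known by \cite{FLTZ,Ku,GPSb} and \cite{Ha,HH}, and there is a recent Floer-theoretic proof for stacks \cite{BHH}. This stop is the skeleton of the fibre of $W$ when the anticanonical class is nef \cite{GS,Zh}. That covers the equivalence in Theorem \ref{main1} for $j=N$, but not for the smaller discs. Windows were realized by varying the stop in \cite{Zh2}.

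The idea of discarding the distant critical values is due to Auroux, Katzarkov and Orlov \cite{AKO}, who carried it out for Hirzebruch surfaces. The decomposition \eqref{sodA} is due to Diemer, Katzarkov and Kerr \cite{DKK}; see also \cite{GW} for the critical points. The conjecture was verified for one non-nef surface in \cite{BDFKK}. Kerr treated weighted blowups of surfaces \cite{Ke08} and the local model of one wall \cite{Ke17}. Iritani \cite{Ir} proved a $K$--theoretic version for weighted blowups between weak Fano stacks. We know of no earlier proof of either theorem in general.

We borrow several ideas. Tropical localization, and the plan of passing from the coordinate ring to sheaves, come from \cite{Ab06}. Smoothed support functions, and the realization of line bundles by rotating the coefficients of $W$, come from Hanlon \cite{Ha}. K\"ahler forms adapted to the monomials appear in \cite{Ha,Zh}. The relation between the Serre functor and rotation of the disc is due to Kontsevich and Seidel.

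\section{Floer cohomology for Lagrangians with boundary on a fibre}

\subsection{Admissible Lagrangians}
Give $Y=(\bC^\star)^n$ a K\"ahler form with an exhausting potential, and use $\prod dz_i/z_i$ to define gradings. Coefficients are in $\bC$. By a \emph{fibration} we mean a map $V\colon Y\to\bC$ with the following properties. It is holomorphic outside a compact set and near its finitely many critical points, its fibres are symplectic elsewhere, and parallel transport does not escape to infinity.

A small perturbation near the critical points makes them non-degenerate, with distinct values. The same holds for paths of fibrations, since these conditions fail in complex codimension one. We make such perturbations without recording them in the notation.

Let $D$ be the disc of radius $r$, and assume that $\partial D$ contains no critical value. \emph{We measure angles clockwise, in full turns}, so that $re^{-2\pi i\alpha}$ has angle $\alpha$.

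\begin{defin}
An \emph{admissible brane} is a graded Lagrangian disc $L\subset V^{-1}(D)$, together with a real number $\alpha(L)$, such that $\partial L=L\cap V^{-1}(\partial D)$ and such that, near $\partial L$, the disc is a parallel transport along the radius of angle $\alpha(L)$.
\end{defin}

Thimbles of vanishing paths which end radially are examples. We use the following standard properties of the Fukaya category of a Lefschetz fibration. See \cite[Section 18]{Se08}, especially Propositions 18.17 and 18.23, and see \cite{Se09,Se12,Se17} for the description by Floer complexes in the total space. Compare also \cite[Section 2]{Ab06} and \cite{GPSa}.

\begin{thm}\label{found}
Admissible branes are the objects of an $A_\infty$ category with these properties.
\begin{enumerate}
\item[(F1)] If $\alpha(L_0)<\dots<\alpha(L_k)<\alpha(L_0)+1$, the morphisms from $L_i$ to $L_{i'}$ for $i<i'$, and their compositions, are given by Floer complexes and counts of polygons. One may use any generic compatible almost complex structure which is standard at infinity and makes $V$ holomorphic near $V^{-1}(\partial D)$.
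\item[(F2)] Isotopic admissible branes are isomorphic, where $\alpha$ may vary continuously. More generally, a path of fibrations with no critical value on $\partial D$ induces a quasi-equivalence, which takes $L_0$ to $L_1$ for every path $L_s$ of admissible branes.
\item[(F3)] Take a basis of disjoint vanishing paths, with angles in an interval of length less than $1$. Their thimbles, ordered by decreasing angle, form an exceptional collection whose endomorphism algebra is the directed algebra of the vanishing cycles. A Hurwitz move acts on this collection by mutation, up to shift.
\end{enumerate}
\end{thm}

The Fukaya--Seidel category is thus the triangulated category generated by the thimbles. It has a full exceptional collection, so it is idempotent complete and has a Serre functor.

\begin{lem}\label{serre}
Up to shift, the Serre functor takes a thimble $\Delta$ to the same Lagrangian with $\alpha(\Delta)$ increased by $1$.
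\end{lem}
\begin{proof}
Make $\Delta$ the last member of a basis. Its left mutation through all the other members is its image under the Serre functor, up to shift \cite{Bo}. The corresponding Hurwitz moves produce a path which is disjoint from the other paths and has the largest angle. This is the original path with its angle increased by $1$.
\end{proof}

\subsection{Graphs}\label{graphs}
We also need the Floer theory of the graphs $\Gamma_f=\{\theta=df(\xi)\}$ in $\bR^n_\xi\times\bR^n_\theta$, with symplectic form $d\theta\wedge d\xi$. All our functions will have bounded derivatives of each order at least two. Two functions are \emph{separated} if their differentials stay a definite distance apart outside a compact set.

For a finite collection of pairwise separated functions, the monotonicity lemma \cite{Si} confines polygons to a compact set. It does so for every almost complex structure which is standard over a large enough ball. The complexes $CF^*(f,g)$ have the usual properties \cite{FO,Ab09}:
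\begin{enumerate}
\item[(G1)] The generators are the critical points of $g-f$, graded by Morse index. The action of a generator is its critical value. The area of a polygon is the action of the output minus the actions of the inputs.
\item[(G2)] Cohomology and products are invariant under deformations through uniformly separated functions.
\item[(G3)] Suppose that $\beta$ is separated from $0$ and has one critical point, a non-degenerate minimum. For small $\epsilon>0$, this generator of $HF^0(f,f+\epsilon\beta)$ acts as the unit.
\end{enumerate}

\section{Tropical geometry}

\subsection{Background}\label{background}
A \emph{circuit} is a primitive vector $\ell\in\bZ^m$ of minimal support with $\sum\ell_ka_k=0$. Write $\one=(1,\dots,1)$ and $\mu=\langle\ell,\one\rangle$. We call $\nu$ \emph{generic} if $\langle\ell,\nu\rangle\ne0$ for every circuit with $\mu=0$, and if the numbers $-\langle\ell,\nu\rangle/\mu$ are distinct for the circuits with $\mu>0$. This excludes finitely many hyperplanes.

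Let $\cK_\lambda$ consist of the sets $I\subset\{1,\dots,m\}$ for which some point of $Q_\lambda$ makes all the inequalities indexed by $I$ equalities. Put
\[
U_\lambda=\{x\in\bC^m:\{k:x_k=0\}\in\cK_\lambda\},\qquad G=\ker\big((\bC^\star)^m\to(\bC^\star)^n\big),
\]
where the homomorphism is given by the $a_k$. For $\lambda$ between $\lambda_j$ and $\lambda_{j+1}$ we write $\cK_j=\cK_\lambda$, and we have $X_j=[U_\lambda/G]$. A vector $d\in\bZ^m$ gives a character of $G$, hence a line bundle $\cO(d)$. We write $d\sim d'$ if the difference is $(\langle a_k,\chi\rangle)_k$ for some $\chi\in\bZ^n$. The canonical bundle is $\cO(-\one)$. Line bundles generate $D^b(X_j)$, because the Cox ring has finite global dimension.

If $\cK_\lambda$ contains the support of a circuit $\ell$, then $\langle\ell,\nu+\lambda\one\rangle=0$. By genericity, $\ell$ is then the only such circuit up to sign, and we may take $\mu>0$. These values of $\lambda$ are the walls.

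Fix a wall $\lambda_j$, with its circuit $\ell$. Let $I_\pm=\{k:\pm\ell_k>0\}$, and set
\[
p=\sum_{k\in I_+}\ell_k,\qquad q=\sum_{k\in I_-}|\ell_k|,\qquad \mu=p-q,\qquad \wt(d)=\langle d,\ell\rangle .
\]
We have $p\ge2$, and $q=0$ exactly when $j=1$. The subscripts $+$, $-$ and $\circ$ will refer to $j$, to $j-1$ and to the wall itself. The slacks $s_k=\nu_k+\lambda-\langle a_k,u\rangle$ satisfy $\sum\ell_ks_k=\mu(\lambda-\lambda_j)$. This gives the usual description of the wall-crossing \cite[Chapter 15]{CLS}:
\begin{gather}
\cK_\pm=\{I\in\cK_\circ: I_\pm\not\subset I\},\label{wall1}\\
I\in\cK_\circ\text{ contains }I_+\text{ or }I_-\ \Longrightarrow\ I\cup I_+\cup I_-\in\cK_\circ.\label{wall2}
\end{gather}

So $X_\pm$ are open substacks of $X_\circ=[U_{\lambda_j}/G]$. Let $E\subset X_+$ be defined by $x_k=0$ for $k\in I_-$. It is a bundle of weighted projective stacks, with weights $(\ell_k)_{k\in I_+}$, over the centre $Z$. Let $\cZ_v\subset D^b(X_+)$ be the thick subcategory generated by the sheaves $\cO_E(d)$ with $\wt(d)=v$. For an interval $J\subset\bZ$, let $\cW_J\subset D^b(X_\circ)$ be the thick subcategory generated by the $\cO(d)$ with $\wt(d)\in J$.

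\begin{thm}[\cite{Ka,BFK,HL}]\label{window}
Restriction $\cW_J\to D^b(X_+)$ is an equivalence if $|J|=p$, and restriction $\cW_J\to D^b(X_-)$ is an equivalence if $|J|=q$. Let
\[
\jmath_w\colon D^b(X_-)\cong\cW_{[w,w+q-1]}\to D^b(X_+)
\]
be the resulting full embedding. Then $\cZ_v\cong D^b(Z)$, and \eqref{sodB} is a semiorthogonal decomposition.
\end{thm}

In \cite{BFK,HL} the windows are defined by weights on the fixed locus. They agree with ours, because the Koszul complex on $(x_k)_{k\in I_\pm}$ shows that line bundles in $p$, respectively $q$, consecutive weights generate $D^b(X_\pm)$.

\begin{lem}\label{Bside}
The category $\cZ_v$ is the right orthogonal of the bundles $\cO(d)$ with $v<\wt(d)<v+p$. If $q>0$, then $\jmath_v$ is the left mutation of $\jmath_{v+1}$ through $\cZ_v$.
\end{lem}
\begin{proof}
The cohomology of $\cO_E(d)$ vanishes for $-p<\wt(d)<0$, so $\cZ_v$ lies in this orthogonal. If $\wt(d)=v$, the Koszul resolution of $\cO_E(d)$ has one term of weight $v$, one of weight $v+q$, and the others strictly between. Since $q<p$, the admissible subcategory $\cZ_v$ and the given bundles together generate $D^b(X_+)$. This proves the first statement.

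The category $\cW_{[v,v+q]}$ embeds in $D^b(X_+)$. The same resolution, the vanishing above and Serre duality give
\[
\cW_{[v,v+q]}=\langle\cZ_v,\cW_{[v+1,v+q]}\rangle=\langle\cW_{[v,v+q-1]},\cZ_v\rangle.
\]
Restriction from this category to $X_-$ annihilates $\cZ_v$, so it is unchanged by the mutation.
\end{proof}

\subsection{The critical values}
We allow phases in the coefficients, and write
\[
y_k=c_kt^{-\nu_k}z^{a_k}\quad(|c_k|=1),\qquad W=\sum y_k,\qquad\varphi=\sum|y_k|.
\]
Unless we say otherwise, $c_k=1$. The estimates below concern $t\to\infty$ and are uniform in $z$ and $c$.

\begin{lem}\label{visible}
For every $\delta_0>0$ there is an $\epsilon_0>0$ with the following property. For large $t$ and all $z$, the set $\{k:|y_k|\ge t^{-\epsilon_0}\varphi\}$ belongs to $\cK_\lambda$ for some $\lambda$ with $|\lambda-\log_t\varphi|<\delta_0$.
\end{lem}
\begin{proof}
For each non-empty $I$, consider the pairs $(\lambda,\epsilon)$ for which some point of $Q_\lambda$ has slacks at most $\epsilon$ for all $k\in I$. They form a closed polyhedron in the half-plane $\epsilon\ge0$, whose slice at $\epsilon=0$ is $\{\lambda:I\in\cK_\lambda\}$. If the slice is empty, $\epsilon$ has a positive lower bound on the polyhedron. Otherwise, points with small $\epsilon$ lie within $O(\epsilon)$ of the slice. Apply this to $u=\log_t|z|$ and $\lambda=\log_t\max|y_k|=\log_t\varphi+o(1)$.
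\end{proof}

Fix $\delta_0$ smaller than half the distance between any two of the numbers $\lambda_j,\lambda'_j$. The indices in the lemma will be called \emph{visible} at $z$. The other monomials are $o(\varphi)$. When $\varphi$ is comparable to $r_j$, the visible set belongs to $\cK_j$, so the visible vectors $a_k$ are independent.

To each wall we attach the radius and the angles
\[
R=\mu\,t^{\lambda_j}\prod_{\ell_k\neq0}|\ell_k|^{-\ell_k/\mu},\qquad \alpha_v=-\frac{v+q/2}{\mu}\quad(v\in\bZ).
\]

\begin{lem}\label{clusters}
For every critical point of $W$ there is a wall such that $\varphi$ is comparable to $R$ and
\[
W^\mu=(-1)^q\,c^\ell R^\mu\,(1+o(1)),\qquad c^\ell=\prod c_k^{\ell_k}.
\]
\end{lem}
\begin{proof}
At a critical point $\sum y_ka_k=0$, so the visible $a_k$ are dependent. Their only relation is the circuit $\ell$ of a wall. Hence $y=s\ell+o(\varphi)$ for some $s\in\bC$ with $|s|$ comparable to $\varphi$, and $W=\mu s(1+o(1))$. Now substitute in the identity $\prod y_k^{\ell_k}=c^\ell t^{\mu\lambda_j}$.
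\end{proof}

For $c=\one$, the critical values attached to the wall therefore lie in discs $B_v$ of radius $o(R)$ about the points $Re^{-2\pi i\alpha_v}$. These are the \emph{clusters}, and $B_{v+\mu}=B_v$.

\begin{lem}\label{count}
Counted with multiplicity, $W$ has $\operatorname{rk}K_0(X_j)$ critical points over $D_j$.
\end{lem}
\begin{proof}
By \cite{BCS,BH}, the rank is $\sum_I|\det(a_k)_{k\in I}|$, summed over the maximal $I\in\cK_j$. By Lemma \ref{clusters}, we must count the zeros of $F=\sum y_ka_k$ in $\{\varphi<r_j\}$. On the boundary of this domain the visible $a_k$ are independent, so $|F|/r_j$ is bounded below. We may therefore count the solutions of $F=r_j\zeta$ instead, where $\zeta\in\bC^n$ is a fixed small vector outside the span of any $n-1$ of the $a_k$.

At a solution, $\varphi$ is comparable to $r_j$, so the visible set $I$ belongs to $\cK_j$. It must be maximal. Writing $\zeta=\sum_I\zeta_ka_k$, we get $y_k=r_j(\zeta_k+o(1))$ for $k\in I$.

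Conversely, for maximal $I$ the equations $y_k=r_j\zeta_k$ with $k\in I$ have $|\det(a_k)_{k\in I}|$ simple solutions. On the logarithmic scale these lie near a vertex of the simple polytope $Q_{\lambda'_j}$, so the other monomials are $o(r_j)$ around them. Each of them thus deforms to exactly one solution of $F=r_j\zeta$.
\end{proof}

\section{Tropical localization}

\subsection{The symplectic form}
We use $\varphi$ itself as K\"ahler potential. Write $z=\exp(x-2\pi i\theta)$ and $\xi=\sum|y_k|a_k$. The metric is $\sum|y_k|\,|d\log y_k|^2$, and the symplectic form is
\[
\omega=\sum d|y_k|\wedge d\arg y_k=2\pi\,d\theta\wedge d\xi .
\]
The map $x\mapsto\xi$ is the gradient of a strictly convex function of superlinear growth, so it is a diffeomorphism of $\bR^n$. The universal cover of $Y$ is thus the space of Section \ref{graphs}, up to scale. Note that $\omega$ is independent of $c$, and that
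\begin{equation}\label{norms}
|dy_k|=O(|y_k|^{1/2}),\qquad|d\varphi|=O(\varphi^{1/2}).
\end{equation}

\begin{lem}\label{dW}
The ratio $|dW|/\varphi^{1/2}$ has a positive lower bound, independent of $t$, on the regions $r_j/3\le\varphi\le3r_j$ and $\varphi\ge r_N$.
\end{lem}
\begin{proof}
The visible $a_k$ are independent there. So there is a tangent vector, bounded in the coordinates $\log z$, on which $d\log y_k$ takes the value $\bar y_k/|y_k|$ for every visible $k$. Its length is $O(\varphi^{1/2})$, and $dW$ takes the value $\varphi(1+o(1))$ on it.
\end{proof}

Thus $|d\varphi|=O(|dW|)$ at infinity, so parallel transport does not escape and $W$ is a fibration.

\begin{rem}
The same vector gives $|d\varphi|=O(|dW|)$ at infinity along the linear interpolation between $\omega$ and the flat form of \cite{Ab06}. The vanishing cycles vary continuously along this family. By Moser's argument, the two forms give the same Fukaya--Seidel category.
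\end{rem}

\subsection{Construction}\label{construction}
Choose cut-off functions $\phi'$ and $\phi''$ with values in $[0,1]$. The first equals $1$ on $[\frac12,2]$ and is supported in $[\frac13,3]$. The second equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For a small constant $\eta>0$, independent of $t$, put
\[
\tW=\sum_k(1-\phi_k)y_k,\qquad\phi_k=\sum_j\phi'(\varphi/r_j)\,\phi''\big(|y_k|/(\eta r_j)\big).
\]
Using \eqref{norms}, we find
\begin{equation}\label{loc}
|\tW-W|\le6m\eta\,\varphi,\qquad|d(\tW-W)|=O\big((\eta\varphi)^{1/2}\big).
\end{equation}
By Lemma \ref{dW}, if $\eta$ is small, the linear path from $W$ to $\tW$ consists of fibrations with the same critical points and critical values. By (F2), we may compute every $\cF_j$ using $\tW$, and we do so from now on.

We can now define the terms of \eqref{sodA}. Let $\cC_v\subset\cF_+$ be generated by the thimbles whose paths start in $B_v$ and, on leaving it, follow the radius of angle $\alpha_v$. We give these branes the angle $\alpha=\alpha_v$.

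To define $\iota_w$, move the end of a vanishing path in $D_-$ to the angle $\alpha_w+\frac1{2\mu}$, and extend the path radially to $\partial D_+$. A basis for $D_-$ becomes part of a basis for $D_+$, with the same vanishing cycles. This gives a full embedding $\iota_w\colon\cF_-\to\cF_+$. By (F3), it takes every thimble to its extension up to shift, and \eqref{sodA} is a semiorthogonal decomposition. Also by (F3), for a thimble $\Delta$ of $\cF_-$ and up to shift,
\begin{equation}\label{mutA}
\iota_v\Delta\text{ is the left mutation of }\iota_{v+1}\Delta\text{ through }\cC_v.
\end{equation}

\section{The admissible Lagrangians $L(d)$}

\subsection{Sections and thimbles}
Fix $j\geq1$. Let $b_k(\xi)$ be the function which is linear on the cones of the fan of $X_j$, equals $1$ on $a_k$, and vanishes on the other ray generators. We set $b_k=0$ if $\{k\}\notin\cK_j$.

\begin{defin}
A function $f$ has \emph{type} $e\in\bR^m$ if there is a constant $C>0$ such that $\langle df,a_k\rangle=e_k$ on $\{b_k\ge C\}$ for every $k$.
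\end{defin}

The functions of a given type form a convex set. It contains the convolution $\psi*\sum e_kb_k$, where $\psi$ is a non-negative mollifier with small support. The sets $\{b_k\ge C\}$ cover the complement of a compact set. So two functions are separated whenever their types differ in every entry.

Let $f$ have type $d+\alpha\one$, with $d\in\bZ^m$ and $\alpha\in\bR$. We replace it by $\delta f(\xi/\delta)$ for small $\delta>0$, which replaces $C$ by $\delta C$. On the region $r_j/2\le\varphi\le2r_j$ the visible set belongs to $\cK_j$, so $b_k(\xi)=|y_k|+o(\varphi)$. Every monomial which survives in $\tW$ there has $|y_k|>\eta r_j$. Hence, on the graph of $df$ over this region,
\[
\tW=e^{-2\pi i\alpha}\sum_k(1-\phi_k)|y_k|.
\]
The sum is close to $\varphi$ and has no critical point, by Lemma \ref{dW} and \eqref{loc}. A Lagrangian which maps submersively to a curve is a parallel transport along that curve. So the part of the graph where $\varphi\le2r_j$ and $|\tW|\le r_j$ is an admissible brane of angle $\alpha$, which we grade by the Morse index.

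We call this brane $L(d)$. By (F2), its isomorphism class is independent of $f$, $\delta$ and $\alpha$. At a wall, we write $L_\pm(d)$ for the branes over $D_\pm$.

\begin{prop}\label{thimble}
Each $L(d)$ is isomorphic to a thimble. At a wall with $q>0$, the path for $L_+(d)$ can be obtained from the path for $L_-(d)$ by extending it along the radius of angle $-\wt(d)/\mu$, with a detour inside any disc $B_v$ that this radius meets.
\end{prop}
\begin{proof}
The brane $L(0)$ with $f=0$ lies in the positive real locus. On it, $\tW$ is real and has a single critical point, the non-degenerate minimum of $\varphi$. So $L(0)$ is the thimble of a real segment. Any other critical value on the segment is moved off it by a small perturbation. The segment for $L_+(0)$ extends the one for $L_-(0)$.

Now consider the loop of fibrations $\tW_s$ with $c_k=e^{2\pi isd_k}$, for $0\le s\le1$. If $f$ has type $d$, the graph of $s\,df$ is admissible for $\tW_s$, with angle $0$. By Lemma \ref{clusters}, no critical value crosses any circle $\partial D_j$. We can therefore carry the vanishing path along by an isotopy of $\bC$ which follows the critical values and fixes these circles. This gives two paths of admissible branes starting at $L(0)$. By (F2), their endpoints are isomorphic, so $L(d)$ is isomorphic to a thimble.

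During the loop the clusters of the wall turn through the angle $-\wt(d)/\mu$, again by Lemma \ref{clusters}. The isotopy may be chosen to rotate the circle of radius $R$ by this amount, except inside the discs $B_v$. This gives the second statement.
\end{proof}

Increasing the angle of $L(d)$ by $1$ without moving the Lagrangian gives $L(d-\one)$. By Lemma \ref{serre}, the Serre functor $\mathsf S$ of $\cF_j$ satisfies
\begin{equation}\label{serreL}
\mathsf S\,L(d)\cong L(d-\one)\quad\text{up to shift.}
\end{equation}

\subsection{Computing Floer groups and products}
In this subsection we discard the indices with $\{k\}\notin\cK_j$. Neither $\cO(d)$ nor $L(d)$ depends on the corresponding entries of $d$. Let $S=\bC[x_1,\dots,x_m]$ be the Cox ring. Its piece $S_d=H^0(X_j,\cO(d))$ is spanned by the monomials $x^e$ with $e\sim d$.

The Floer theory of finitely many branes $L(d)$ can be computed as in Section \ref{graphs}. Indeed, choose their angles as in (F1), so that all their lifts to the universal cover are separated. Polygons then lie over a bounded set of values of $\xi$. Rescaling by a small $\delta$ moves this set into a neighbourhood of the torus $\xi=0$, where (F1) lets us choose the almost complex structure freely. Summing over lifts gives
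\begin{equation}\label{lifts}
\Hom^*(L(d),L(d'))=\bigoplus_{e\sim d'-d}HF^*(f,g_e),
\end{equation}
where $g_e-f$ has type $e+\epsilon\one$ and $0<\epsilon<1$.

We will use the functions $h_k=\psi*\max(b_k-1,0)$. The type of $h_k$ is the $k$th basis vector, and its support lies in $\{b_k>\frac12\}$. Since $b_k$ is homogeneous and $\psi$ has small support, the radial derivative of $h_k$ is non-negative, and is positive where $h_k>0$.

Add to $\sum h_k$ a non-decreasing function of $|\xi|$ which equals $|\xi|^2$ near $0$, has positive derivative wherever $\xi\neq0$ and all $h_k$ vanish, and is eventually constant. The result is a function $\beta$ of type $\one$. For $e\ge0$ and $\epsilon>0$, the only critical point of $\sum e_kh_k+\epsilon\beta$ is a non-degenerate minimum at the origin, with value $0$.

\begin{lem}\label{ring}
The groups $\Hom^i(L(d),L(d'))$ vanish for $i<0$. There are maps
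\[
S_{d'-d}\to\Hom^0(L(d),L(d'))
\]
compatible with products and units. If $d'-d$ is ample, this map is an isomorphism onto $\Hom^*(L(d),L(d'))$.
\end{lem}
\begin{proof}
The first statement follows from (G1). The pairs $(f,g)$ for which $g-f$ has a type with positive entries form a convex set. So (G2) identifies $HF^*(f,g)$ canonically with $HF^*(f,f+\epsilon\beta)=\bC$. Let $u$ be the class corresponding to the unit. The analogous set of triples is also convex, so $u\cdot u=u$. These identifications commute with deck transformations. We send $x^e$ to the class $u$ in the summand of \eqref{lifts} indexed by $e$.

Suppose that $d'-d$ is ample and $e\sim d'-d$. Then $\sum(e_k+\epsilon)b_k$ is convex for small $\epsilon$, and so is its convolution with $\psi$. If some $e_k$ is negative, this convex function is unbounded below and has no critical point. The corresponding summand of \eqref{lifts} therefore vanishes.
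\end{proof}

We record a consequence of (G2) and (G3). Let $(f,g)$ be a pair as in the proof, and let $f'$ be uniformly separated from the segment joining $f$ to $g$. Then
\begin{equation}\label{unit}
u\colon HF^*(f',f)\to HF^*(f',g)\quad\text{is an isomorphism.}
\end{equation}

Take a dg model for the full subcategory on the $L(d)$. It has no cohomology in negative degrees, so its truncation to non-positive degrees is quasi-equivalent to its $H^0$. The maps of Lemma \ref{ring} therefore lift to an $A_\infty$ functor on free graded $S$--modules. Passing to twisted complexes, we obtain an exact functor
\[
P\colon D^b([\bC^m/G])\to\cF_j,\qquad\cO(d)\mapsto L(d).
\]

\begin{lem}\label{koszul}
If $I\notin\cK_j$, then $P$ annihilates every twist of the Koszul complex on $(x_k)_{k\in I}$.
\end{lem}
\begin{proof}
The terms of the complex are $\cO(d+\one_T)$ for $T\subset I$, where $\one_T$ is the indicator vector. Let $K$ be its image. Since $K$ is built from the branes $L(d')$, it suffices to show that $\Hom^*(L(d'),K)=0$ for every $d'$. We may do this one lift at a time.

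Choose $g$ of type $d$, and positive integers $n(T)$ which are distinct and increase with $T$. Represent the terms of $K$ by
\[
g_T=g+\sum_{k\in T}h_k+\epsilon\,n(T)\,\beta,
\]
with a further perturbation much smaller than $\epsilon$ for genericity. For $T\subsetneq T'$, the complex $CF^*(g_T,g_{T'})$ has a single generator, of degree $0$ and action $O(\epsilon)$, which represents $u$. Higher products of these generators vanish for degree reasons. With the Koszul signs, they therefore define a twisted complex. It is isomorphic to $K$, because in the absence of morphisms of negative degree a convolution is unique.

Represent the lift of $L(d')$ by a function $f$ whose type has entries in $\frac12+\bZ$. Choose it so that all the functions $F_T=g+\sum_{k\in T}h_k-f$ are Morse. We must show that $\bigoplus_TCF^*(f,g_T)$, with the twisted differential, is acyclic. For small $\epsilon$, its generators are the pairs $(T,\zeta)$ with $\zeta$ a critical point of $F_T$, and their actions are $F_T(\zeta)+O(\epsilon)$.

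Since $I\notin\cK_j$, each of the finitely many points $\zeta$ has a neighbourhood on which some $h_k$ with $k\in I$ vanishes. Fix such an index $k=k(\zeta)$. Choose small disjoint balls $U_\zeta$ well inside these neighbourhoods. Over $\partial U_\zeta$, the graph $\Gamma_f$ is a definite distance from all the $\Gamma_{g_T}$. By monotonicity, a polygon whose side on $\Gamma_f$ reaches $\partial U_\zeta$ has area at least some $\hbar>0$, independent of $\epsilon$.

Filter the complex by the value $F_T(\zeta)$. By (G1), the differential respects this filtration, and the graded differential counts polygons of area $O(\epsilon)$. These do not change $\zeta$. Filter the part belonging to $\zeta$ once more, by the size of $T-\{k(\zeta)\}$. We are left with two-term complexes
\[
(T,\zeta)\to(T\cup\{k\},\zeta),\qquad k=k(\zeta)\notin T.
\]
It remains to see that each of these maps is non-zero.

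Its coefficient counts triangles of area $O(\epsilon)$, so it depends only on the restriction of $f$ to $U_\zeta$. We may thus alter $f$ outside $U_\zeta$. Do so by interpolating from $F_T$ to its quadratic Taylor polynomial at $\zeta$, and then multiplying the quadratic part by an increasing radial factor which becomes a large constant before the support of $h_k$ is reached. Neither step creates a critical point. For all $0\le\tau\le1$, the function $F_T+\tau h_k$ now has $\zeta$ as its only critical point, and its differential is large at infinity. Our coefficient is then the matrix of multiplication by $u$ between two one-dimensional groups. It is non-zero by \eqref{unit}.
\end{proof}

\begin{prop}\label{ff}
The functor $P$ descends to a fully faithful functor $\Phi\colon D^b(X_j)\to\cF_j$.
\end{prop}
\begin{proof}
The category $D^b(X_j)$ is the quotient of $D^b([\bC^m/G])$ by the complexes supported on the subspaces $\{x_k=0:k\in I\}$ with $I\notin\cK_j$. These complexes are generated by those of Lemma \ref{koszul}. So $P$ descends.

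Ample bundles on $X_j$ have no higher cohomology. By Lemma \ref{ring}, $\Phi$ is therefore bijective on $\Hom^*(\cO(d),\cO(d'))$ whenever $d'-d$ is ample. For fixed $d$, these bundles $\cO(d')$ generate $D^b(X_j)$. To see this, let $H$ be the pullback of a very ample bundle on the coarse space. The Koszul complex of its sections expresses any line bundle in terms of its twists by arbitrarily high powers of $H$. So $\Phi$ is bijective on $\Hom^*(\cO(d),-)$ for every $d$, and hence is fully faithful.
\end{proof}

\subsection{Generation}

\begin{proof}[Proof of Theorem \ref{main1}]
In view of Propositions \ref{thimble} and \ref{ff}, we need only show that the image $\cB$ of $\Phi$ is all of $\cF_j$. Since $D^b(X_j)$ is smooth and proper \cite{BLS}, the subcategory $\cB$ is admissible. By \eqref{serreL} we have $\mathsf S\cB=\cB$, so the left and right orthogonals of $\cB$ agree. Therefore
\[
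\cF_j=\cB\oplus\cB^\perp .
\]
The thimbles of a basis are exceptional, so each lies in one of the two summands. Those lying in $\cB$ give a basis of $K_0(\cB)=K_0(X_j)$. By Lemma \ref{count}, they are all of the thimbles.
\end{proof}

\subsection{Crossing a wall}
Fix a wall. The functions $b_k$ below are those of $X_+$.

\begin{prop}\label{orth}
If $v<\wt(d)<v+p$, then $\Hom^*(L_+(d),\cC_v)=0$.
\end{prop}
\begin{proof}
Put $e=d+(\alpha_v-\frac12)\one$. Then $\langle e,\ell\rangle=\wt(d)-v-p/2$, so
\begin{equation}\label{range}
|\langle e,\ell\rangle|\le p/2-1 .
\end{equation}
Represent $L_+(d)$ by the rescaling of $\psi*\sum e_kb_k$, with angle $\alpha_v-\frac12$. Let
\[
\kappa=\frac{1-\cos(2\pi/p)}{2p}\in(0,\tfrac12].
\]
We will show that, for small $\delta$, this brane lies over the half-plane
\begin{equation}\label{halfplane}
\Re\big(e^{2\pi i\alpha_v}\tW\big)<(1-\kappa/2)R .
\end{equation}
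The thimbles which generate $\cC_v$ lie over the complement, and their angle exceeds that of our brane by $\frac12$. The proposition then follows from (F1).

For a maximal cone $\sigma$, let $\theta_\sigma$ be the gradient of $\sum e_kb_k$ on $\sigma$. As $\delta\to0$, the brane accumulates only at points $(\xi,\theta)$ such that $\varphi\le2r_+$ and $\theta$ is a convex combination of the $\theta_\sigma$ with $\xi\in\sigma$. By compactness, it suffices to prove \eqref{halfplane} at such a point. Put $\chi_k=\langle a_k,\theta\rangle-e_k$. Then $\chi_k=0$ whenever $b_k(\xi)>0$, and
\[
-\Re\big(e^{2\pi i\alpha_v}W\big)=\Sigma,\qquad\text{where }\Sigma=\sum_k|y_k|\cos2\pi\chi_k .
\]
We take $\eta$ so small that $6m\eta\le\kappa/2$ at every wall. By \eqref{loc}, it is then enough to prove
\begin{equation}\label{key}
\Sigma\ge\kappa\varphi/2-(1-\kappa)R .
\end{equation}
This is clear if $\varphi\le R/4$, so assume that $\varphi>R/4$. By Lemma \ref{visible} and \eqref{wall1}, the visible set $I$ belongs to $\cK_\circ$. Define $\rho=\min_{k\in I_+}|y_k|/\ell_k$.

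\begin{claim}
For every $k$ we have $b_k(\xi)=|y_k|-\rho\ell_k+o(\varphi)$.
\end{claim}
If $I_+\not\subset I$, then $I\in\cK_+$ and $\rho=o(\varphi)$. The claim follows because $b_k$ is Lipschitz. Otherwise $I\cup I_-\in\cK_\circ$ by \eqref{wall2}, and
\[
\xi=\sum_{k\in I\cup I_-}(|y_k|-\rho\ell_k)a_k+o(\varphi).
\]
The coefficients are non-negative, and one of those indexed by $I_+$ vanishes. By \eqref{wall1}, the sum is supported on a cone of $X_+$, which proves the claim.

\smallskip
If $\chi_k\ne0$ then $b_k(\xi)=0$. By the claim, $|y_k|=\rho\ell_k+o(\varphi)$ if such an index lies in $I_+$, and $|y_k|=o(\varphi)$ if it does not. Consequently
\begin{equation}\label{Sigma}
\Sigma=\varphi-\rho\sum_{k\in I_+}\ell_k(1-\cos2\pi\chi_k)+o(\varphi).
\end{equation}
If $b_k(\xi)=0$ for some $k\in I_-$, the claim gives $\rho=o(\varphi)$, and \eqref{key} follows.

Otherwise, every maximal cone $\sigma$ containing $\xi$ contains the rays indexed by $I_-$. By \eqref{wall1} and \eqref{wall2}, it contains all but one of those indexed by $I_+$. Now $\sum\ell_k\chi_k=-\langle e,\ell\rangle$ for every $\theta$. So at $\theta_\sigma$ the $\chi_k$ with $k\in I_+$ vanish, except for one which has the sign of $-\langle e,\ell\rangle$. Taking convex combinations and using \eqref{range}, we get
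\[
\sum_{k\in I_+}\ell_k|\chi_k|=|\langle e,\ell\rangle|\le p/2-1.
\]
Hence $|\chi_k|\le\frac12-\frac1p$ for some $k\in I_+$, and
\begin{equation}\label{cos}
\sum_{k\in I_+}\ell_k(1-\cos2\pi\chi_k)\le2p(1-\kappa).
\end{equation}

It remains to bound $\rho$. The relation among the monomials gives
\[
\rho^p\le\prod_{k\in I_+}\Big(\frac{|y_k|}{\ell_k}\Big)^{\ell_k}=\Big(\frac R\mu\Big)^\mu\prod_{k\in I_-}\Big(\frac{|y_k|}{|\ell_k|}\Big)^{|\ell_k|}.
\]
The exponents on the right add up to $p$. The inequality of arithmetic and geometric means thus yields $p\rho\le R+\sum_{I_-}|y_k|$. Also $p\rho\le\sum_{I_+}|y_k|$, so $2p\rho\le R+\varphi$. Combining this with \eqref{Sigma} and \eqref{cos}, we obtain
\[
\Sigma\ge\varphi-(1-\kappa)(R+\varphi)+o(\varphi)=\kappa\varphi-(1-\kappa)R+o(\varphi).
\]
The error terms are independent of $d$ and $v$, so \eqref{key} holds for all of them once $t$ is large.
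\end{proof}

\begin{prop}\label{windowA}
If $w\le\wt(d)\le w+q-1$, then $\iota_wL_-(d)\cong L_+(d)$ up to shift.
\end{prop}
\begin{proof}
Suppose that $v<\wt(d)<v+q$. Proposition \ref{orth} then applies to both $d$ and $d+\one$. By \eqref{serreL}, there are no morphisms between $L_+(d)$ and $\cC_v$ in either direction.

By Proposition \ref{thimble}, $L_+(d)$ is the extension of the thimble $L_-(d)$ at the angle $-\wt(d)/\mu$. Slide this extension to the angle $\alpha_w+\frac1{2\mu}$, where it gives $\iota_wL_-(d)$. In the coordinate $-\mu\alpha-q/2$, the cluster of index $v$ sits at $v$, and the path moves from $\wt(d)-q/2$ to $w-\frac12$. Both of these numbers lie strictly between $\wt(d)-q$ and $\wt(d)$. So every cluster that the path meets satisfies $v<\wt(d)<v+q$.

Each time the path crosses a critical value, its thimble is mutated through a thimble of such a $\cC_v$, by (F3). The orthogonality shows that none of these mutations changes the object, up to shift.
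\end{proof}

\subsection{Completing the argument}

\begin{proof}[Proof of Theorem \ref{main2}]
Call an equivalence $D^b(X_j)\to\cF_j$ \emph{marked} if it takes every $\cO(d)$ to a shift of $L(d)$. Theorem \ref{main1} provides a marked equivalence for $j=N$. We descend one wall at a time, starting from a marked equivalence $\Phi_+$.

By Theorem \ref{main1} for $X_-$ and Theorem \ref{window}, the branes $L_-(d)$ with $w\le\wt(d)\le w+q-1$ generate $\cF_-$. Proposition \ref{windowA} therefore gives
\begin{equation}\label{images}
\iota_w\cF_-=\Phi_+\jmath_wD^b(X_-)\quad\text{for every }w.
\end{equation}
When $q=0$, both sides vanish.

Proposition \ref{orth} and Lemma \ref{Bside} give $\cC_v\subset\Phi_+\cZ_v$ for every $v$. Each term of \eqref{sodA} is thus contained in the image of the corresponding term of \eqref{sodB}. Both are semiorthogonal decompositions, so the inclusions are equalities. Hence $\Phi_+\cZ_v=\cC_v$ for every $v$.

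If $q=0$ we have finished. Otherwise, use \eqref{images} to define the equivalence $\Phi_-=\iota_w^{-1}\Phi_+\jmath_w$, for the chosen $w$. To continue the induction we must check that $\Phi_-$ is marked. Given $d$, consider the assertion
\[
\iota_vL_-(d)\cong\Phi_+\jmath_v\cO(d)\quad\text{up to shift.}
\]
It holds for $v=\wt(d)$, by Proposition \ref{windowA}. By \eqref{mutA} and Lemma \ref{Bside}, both sides at $v$ are obtained from those at $v+1$ by left mutation through $\cC_v=\Phi_+\cZ_v$. Right mutation reverses this step. The assertion therefore holds for every $v$, and the case $v=w$ says that $\Phi_-$ is marked.
\end{proof}

\end{document}
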